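\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Bil}{Bil}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
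\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coind}{coind}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}\newcommand{\fY}{\mathfrak Y}
\newcommand{\oG}{\overline G}\newcommand{\tM}{\widetilde M}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\St}{\mathrm{St}}\newcommand{\rel}{\mathrm{rel}}
\newcommand{\sh}{\mathsf h}\newcommand{\se}{\mathsf e}\newcommand{\sD}{\mathsf D}
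\newcommand{\be}{\begin{enumerate}[(a)]}\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title[The Drinfeld tower and Galois deformations]{Locally analytic representations from the Drinfeld tower and deformations of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any finite extension of $\Q_p$ and let $\pi$ be a supercuspidal representation of $GL_2(F)$. We determine the category of locally $F$-analytic representations generated under extensions by $\pi$ and by the representation attached to $\pi$ in the coherent cohomology of the Drinfeld tower, together with all higher extension groups. Its derived category is that of coherent sheaves on a space of $F$-analytic Galois deformations, with support on the line of Hodge filtrations. In weight one, the non-commutative deformation ring of the Drinfeld representation is isomorphic to the $F$-analytic deformation ring of the Langlands parameter.
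\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $F$ be a finite extension of $\Q_p$ with uniformiser $\varpi$, let $G=GL_2(F)$, and let $D$ be the quaternion division algebra over $F$. Fix a large finite extension $K$ of $F$ and write $\Omega$ for Drinfeld's upper half-plane over $K$. The Drinfeld tower \cite{Dri} attaches to each finite-dimensional smooth representation $\rho$ of $D^\times/\varpi^\Z$ a $G$-equivariant vector bundle with connection $\cV_\rho$ on $\Omega$. Ardakov and Wadsley \cite{AW1} classified the torsion equivariant line bundles with connection by characters of $\cO_D^\times$, and Taylor \cite{Tay} extended this to higher rank. The purpose of the classification, pursued in \cite{AW2}, was to understand the global sections of these bundles as modules over the algebra $D(G)$ of locally $F$-analytic distributions.

Suppose that $\rho$ is absolutely irreducible of dimension greater than one, with central character $\chi$. Let $\pi$ be the supercuspidal representation of $G$ that corresponds to the dual of $\rho$ under the Jacquet--Langlands correspondence, and let $\pi'$ be its linear dual. Put
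\[ M_0=\pi',\qquad M_1=\cV_\rho(\Omega),\qquad \tM=(\cV_\rho\otimes\Omega^1)(\Omega),\qquad S=(\cV_\rho\otimes\cO(-1))(\Omega).\]
By work of Qiu and Su \cite{QS} these $D(G)$-modules are coadmissible, that is, dual to admissible locally analytic representations. We say that $S$ has \emph{weight one}. Its central character is $\zeta(z)=z\chi(z)$ and its infinitesimal character is singular. By a theorem of Colmez, Dospinescu and Nizio\l{} \cite{CDN}, the de Rham complex of $\cV_\rho$ gives an exact sequence
\begin{equation}\label{dRseq} 0\to M_1\to \tM\to V\otimes M_0\to 0,\qquad \dim_KV=2,\end{equation}
and the lines $L\subset V$ are the possible Hodge filtrations of a Galois representation with the same smooth parameter as $\pi$. Let $N_L\subset\tM$ be the preimage of $L\otimes M_0$. When $F=\Q_p$, the dual of $N_L$ is the representation given by the $p$-adic local Langlands correspondence \cite{DLB}. For general $F$, it is the space of locally $F$-analytic vectors that one finds in the completed cohomology of Shimura curves \cite{QS}.

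So the correspondence is understood here on the level of individual representations. One expects more. Pa\v{s}k\=unas \cite{Pas} described whole categories of Banach representations of $GL_2(\Q_p)$ by Galois deformation rings, and Emerton, Gee and Hellmann \cite{EGH} predict a relation between locally analytic representations and coherent sheaves on moduli of $(\varphi,\Gamma)$-modules. We prove a theorem of this kind for the representations above, for every $F$, every $p$ and every level of the tower.

\subsection{The main results}
All extensions are taken with fixed central character. We write $D(G)_\chi$ for the quotient of $D(G)$ defined by $\chi$, and $\langle X_1,\dots,X_n\rangle$ for the category of modules having a finite filtration with graded pieces among the $X_i$.

Let $\sigma\colon\Gal(\overline F/F)\to GL_2(K)$ be the Langlands parameter of $\rho$. It is absolutely irreducible and has finite image. A deformation of $\sigma$ is \emph{$F$-analytic} if its Sen operator vanishes at each embedding $F\to K$ other than the given one. Let $R_\sigma$ be the complete local $K$-algebra that classifies $F$-analytic deformations with fixed determinant. The remaining component of the Sen operator is an endomorphism $\Theta$ of a free $R_\sigma$-module of rank two.

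\begin{MainThm}\label{ThmA}
The category $\langle S\rangle$ is equivalent to the category of $R_\sigma$-modules of finite length, in such a way that the Casimir operator acts as the discriminant of $\Theta$. The functor $\sD^b\langle S\rangle\to\sD(D(G)_\zeta)$ on derived categories is fully faithful. In particular $\Ext^*_G(S,S)$ is an exterior algebra on three generators.
\end{MainThm}

Let $\fY_\sigma\to\Spec R_\sigma$ be the scheme of $\Theta$-stable lines. Its closed fibre is a projective line $\bP$, and we fix any isomorphism $\bP\cong\bP(V)$. Modifying a $(\varphi,\Gamma)$-module along a $\Theta$-stable line changes its weights from $(0,0)$ to $(0,1)$. Thus $\fY_\sigma$ plays the role of the formal neighbourhood of the de Rham locus among $F$-analytic $(\varphi,\Gamma)$-modules with these weights; compare \cite[\S3]{Wu}. Let $\sD^b_\bP(\fY_\sigma)$ be the derived category of bounded complexes with coherent cohomology supported set-theoretically on $\bP$.

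\begin{MainThm}\label{ThmB}
There is a fully faithful triangulated functor
\[ \sD^b_\bP(\fY_\sigma)\longrightarrow\sD(D(G)_\chi)\]
that sends $\cO_\bP$ to $M_1$, $\cO_\bP(-1)[1]$ to $M_0$, and the skyscraper sheaf at $L\in\bP(K)$ to $N_L$. Its essential image is $\sD^b\langle M_0,M_1\rangle$. The abelian category $\langle M_0,M_1\rangle$ is equivalent to the category of finite-dimensional nilpotent representations of the quiver with two vertices, arrows $a_1,a_2\colon0\to1$ and $b_1,b_2\colon 1\to0$, and relations
\[ a_1b_ja_2=a_2b_ja_1,\qquad b_1a_jb_2=b_2a_jb_1\qquad(j=1,2).\]
\end{MainThm}

\begin{MainCor}\label{CorC} Let $L\ne L'$ be lines in $V$.
\be
\item The category $\langle N_L\rangle$ is equivalent to the category of modules of finite length over $\widehat\cO_{\fY_\sigma,L}\cong K[[t_1,t_2,t_3]]$.
\item $\Ext^*_G(N_L,N_L)\cong\bigwedge^*K^3$ as algebras, and $\Ext^*_G(N_L,N_{L'})=0$.
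\item $\Ext^i_G(M,N)$ is dual to $\Ext^{3-i}_G(N,M)$ for all $M,N\in\langle M_0,M_1\rangle$.
\ee
\end{MainCor}

The same statements hold in every regular algebraic weight (Remark \ref{weights}).

Two things are not proved. We do not show that $\langle M_0,M_1\rangle$ is a block of the category of all coadmissible modules of finite length. Also, the equivalences come from isomorphisms of rings which match $\Theta$ with an operator defined by translation functors; we do not compare them with completed cohomology away from the closed points. For $F=\Q_p$, Corollary \ref{Qp} shows that an equivalence as in Corollary \ref{CorC}(a) is realised by the $p$-adic Langlands correspondence itself.

\subsection{Motivation and method}
For $F=\Q_p$ one can manufacture deformations of representations of $G$ out of Galois deformations. Our proof uses no such construction: apart from the results quoted in Theorem \ref{known}, it takes place on $\Omega$ and on the Bruhat--Tits tree.

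We first show that passing to global sections does not change the extension groups between equivariant connections. This comes down to a short identity in the Weyl algebra, and it gives the dimensions of all the groups $\Ext^i_G(M_j,M_k)$.

Dimensions do not determine the category. A priori $\langle S\rangle$ is the category of modules over a non-commutative local ring $A$, and the dimensions are just as consistent with a quantisation of $K[[x,y,z]]$. The main step is to prove that $A$ is commutative, which we do by a form of Gelfand's trick. Residues on annuli define a duality on $\langle S\rangle$, and so an anti-automorphism $\iota$ of $A$. A computation with logarithmic forms on $\Omega\times\Omega$ shows that $\iota$ is trivial on the tangent space. Translation to regular weight produces a matrix $X\in M_2(A)$ whose square is the Casimir operator, and this relation then forces $\iota$ to be trivial to all orders. In the end $X=2\Theta$.

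\subsection{An overview of related work}
The group $\Ext^1_G(M_0,M_1)$ was computed by Ding \cite{Din1} for $F=\Q_p$. Su \cite{Su} computed it and $\Ext^1_G(M_1,M_0)$ for all $F$. The use of translation functors in this setting is due to Ding \cite{Din2} and Su, and Lemma \ref{transl} is contained in \cite{Su}. That the Casimir operator should match the Sen operator goes back to Dospinescu \cite{Dos}, and Wu \cite{Wu} related translation functors to Grothendieck's resolution on the Galois side.

The closest work is that of Li, Su and Wu \cite{LSW}. Following an idea of Fargues \cite{Far}, they show that Serre duality on Drinfeld spaces realises Bernstein--Zelevinsky duality. Proposition \ref{duality} is an elementary one-dimensional form of their theorem and rests on the same idea of using two \v Cech resolutions. For $F=\Q_p$ and $\chi=1$ they prove that $\Ext^i_G(N_L,N_L)$ is dual to $\Ext^{3-i}_G(N_L,N_L)$, and they announce the computation of these groups, and of the derived category, in that case as future work. A categorical correspondence in the Banach setting for $GL_2(\Q_p)$ is the subject of \cite{DEG}.

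The algebra in Theorem \ref{ThmB} is the non-commutative resolution of the conifold; see \cite{VdB}. Our deduction of Theorem \ref{ThmB} from Theorem \ref{ThmA} is modelled on Soergel's Struktursatz \cite{Soe}.

\subsection{Conventions and notation}
The field $K$ contains $\sqrt\varpi$ and all conjugates of $F$, and we allow ourselves to enlarge it finitely many times, depending on $\rho$. We write $q$ for the size of the residue field of $F$, $\cL(X,Y)$ for the space of continuous linear maps, and $X'=\cL(X,K)$. As $K$ is discretely valued, every exact complex of $K$-Banach spaces is split.

Let $Z$ be the centre of $G$, let $\oG=G/Z$ and let $\fg=\mathfrak{sl}_2(K)$. Let $W$ be the standard representation. We view $\Omega$ inside the space $\bP^1$ of lines in $W$, with coordinate $z$, so that $\cO(-1)\subset W\otimes\cO$ and $\Omega^1=\cO(-2)\otimes\det^{-1}$. The Casimir element $\fc\in U(\fg)$ is normalised to act on $\Sym^kW$ by $(k+1)^2$. It is central in $D(G)$.

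The group $J_0=Z\cdot GL_2(\cO_F)$ is the stabiliser of a vertex of the Bruhat--Tits tree, and $J_1$ is the stabiliser of an edge containing this vertex. The character $\epsilon\colon J_1\to\{\pm1\}$ gives the action on the orientations of the edge.

\section{Background from homological algebra}

\subsection{Categories of successive extensions}

\begin{lem}\label{bricks}
Let $X_1,\dots,X_n$ be modules over a $K$-algebra such that $\dim\Hom(X_i,X_j)=\delta_{ij}$ and $\dim\Ext^1(X_i,X_j)<\infty$. Let $\cC=\langle X_1,\dots,X_n\rangle$.
\be
\item $\cC$ is closed under kernels, cokernels and extensions, and its simple objects are the $X_i$.
\item There are exact $K$-linear functors $\Phi_i$ from $\cC$ to finite-dimensional vector spaces with $\dim\Phi_i(X_j)=\delta_{ij}$. Every exact $K$-linear functor from $\cC$ to finite-dimensional vector spaces is a direct sum of copies of these.
\item $\bigoplus\Phi_i$ identifies $\cC$ with the category of finite-dimensional continuous modules over $\End(\bigoplus\Phi_i)$. This ring is the quotient of the completed path algebra of the $\Ext^1$-quiver by a closed ideal inside the square of the radical.
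\item The map $\Ext^i_\cC\to\Ext^i$ is bijective for $i\le1$ and injective for $i=2$.
\ee
\end{lem}
\begin{proof} These are standard: see \cite[1.2]{Rin} for (a), \cite[Chapter IV]{Gab} for (b) and (c), and \cite[3.1.17]{BBD} for (d).\end{proof}

The $X_i$ need not be simple modules, and we shall never need to know whether $M_1$ or $S$ is irreducible.

\subsection{Modules over distribution algebras}
Let $J$ be an open subgroup of $G$ containing $Z$, and let $\theta$ be a locally analytic character of $Z$. We write $\Ext_J$ for extension groups in the category of all $D(J)_\theta$-modules. Coadmissible modules are closed under extensions in this category \cite{ST1}. Since $D(G)_\theta$ is free over $D(J)_\theta$, Shapiro's lemma holds for the induction and coinduction functors $\ind_J^G$ and $\coind_J^G$.

By \cite[Proposition 3.1]{ST2}, the complex $D(J)_\theta\otimes\bigwedge^\bullet\fg$ resolves the algebra of smooth distributions $D^\infty(J)_\theta=D(J)_\theta/\fg D(J)_\theta$. So for a module $Y$ over the latter there are spectral sequences
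\begin{equation}\label{HS}
\Ext^i_{D^\infty(J)_\theta}(Y,H^j(\fg,X))\Rightarrow\Ext^{i+j}_J(Y,X),\qquad
\Ext^i_{D^\infty(J)_\theta}(H_j(\fg,X),Y)\Rightarrow\Ext^{i+j}_J(X,Y).
\end{equation}
Note that $H_j(\fg,X)\cong H^{3-j}(\fg,X)$.

For $\theta=1$ put $H^i(J/Z,X)=\Ext^i_J(K,X)$ and $H_i(J/Z,X)=\Tor_i^{D(J/Z)}(K,X)$. If $J/Z$ is compact, its Haar measure is an idempotent $e_J\in D^\infty(J/Z)$, and
\begin{equation}\label{compact} H^i(J/Z,X)=e_JH^i(\fg,X)\cong H_{3-i}(J/Z,X).\end{equation}
The chain complex of the tree is a projective resolution of $K$ over $D^\infty(\oG)$ of length one. Write $H^i_\infty(Y)$ and $H_i^\infty(Y)$, $i=0,1$, for the cohomology of $e_{J_0}Y\to e_{J_1}(Y\otimes\epsilon)$ and the homology of $e_{J_1}(Y\otimes\epsilon)\to e_{J_0}Y$. We obtain natural exact sequences
\begin{align}
0\to H^1_\infty(H^{i-1}(\fg,X))\to H^i(\oG,X)\to H^0_\infty(H^i(\fg,X))\to0,\label{SEScoh}\\
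0\to H_0^\infty(H_i(\fg,X))\to H_i(\oG,X)\to H_1^\infty(H_{i-1}(\fg,X))\to0.\label{SEShom}
\end{align}
If $Y$ is smooth then $H_0^\infty(Y)$ is the space of coinvariants $Y_G$.

By a \emph{Banach representation} of $J$ we mean a Banach space $B$ with an action $J\to\cL(B,B)$ that is locally $F$-analytic for the operator norm. Then $B'$ is a Banach representation too.

\begin{prop}\label{compare}
Suppose that $J/Z$ is compact. Let $N$ be a coadmissible $D(J)_\theta$-module and let $B$ be a Banach representation of $J$ with central character $\theta$. Then $H^i(\fg,\cL(N,B))$ is smooth, and
\[\Ext^i_J(N,B)\cong H^i(\fg,\cL(N,B))^J,\]
naturally in $B$ and compatibly with restriction and corestriction.
\end{prop}
\begin{proof}
Choose a uniform open subgroup $H$ of $SL_2(F)$ that is normal in $J$. Then $D(J)_\theta$ is a crossed product of $D(H)$ with a finite group, so $\Ext^i_J=(\Ext^i_{D(H)})^J$. Write $D(H)=\varprojlim D_r$ as in \cite{ST1}. The $D_r$ are Noetherian Banach algebras, flat over $D(H)$, to which the coproduct and the antipode extend. For $r$ close to $1$ the space $B$ is a $D_r$-module, and with $N_r=D_r\otimes_{D(H)}N$ we have
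\[\Ext^i_{D(H)}(N,B)=\Ext^i_{D_r}(N_r,B).\]

Let $Q$ be a finitely generated $D_r$-module. Then $\cL(Q,B)$ is a $D_r$-module, so $H^i(\fg,\cL(Q,B))$ is a module over $D_r/\fg D_r$. This algebra is finite-dimensional by \cite[Theorem 1.4.2]{Koh1}, so $H$ acts through a finite quotient. Therefore $Q\mapsto H^i(\fg,\cL(Q,B))^H$ is a $\delta$-functor, equal to $\Hom_{D_r}(Q,B)$ in degree zero.

We claim that it vanishes on $Q=D_r$ in positive degrees. The rule $\phi\mapsto(h\mapsto h^{-1}\phi(h))$ defines, by way of the coproduct and antipode, an automorphism of $\cL(D_r,B)$ that replaces the action on $B$ by the trivial one. After this change the Chevalley--Eilenberg complex is $\cL(\bigwedge^\bullet\fg\otimes D_r,B)$. By flatness $\bigwedge^\bullet\fg\otimes D_r$ resolves $D_r/\fg D_r$, and this resolution is split as a complex of Banach spaces. The claim follows, and so $\Ext^i_{D_r}(Q,B)\cong H^i(\fg,\cL(Q,B))^H$.

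Explicitly, if $Q_\bullet\to N_r$ is a resolution by free modules of finite rank, the isomorphism is induced by
\[\Hom_{D_r}(Q_\bullet,B)\to C^\bullet(\fg,\cL(Q_\bullet,B))\xleftarrow{\ \sim\ }C^\bullet(\fg,\cL(N_r,B)).\]
Comparing resolutions shows that it is compatible with maps of $B$, with conjugation, with increasing $r$ and with shrinking $H$. Since $\cL(N,B)=\varinjlim\cL(N_r,B)$, it remains to pass to the limit and take $J$-invariants.
\end{proof}

Now let $\{i,j\}=\{0,1\}$, let $B_i$ and $B_j$ be Banach representations of $J_i$ and $J_j$ with central character $\theta$, and let $f\colon B_i\to B_j$ be continuous and $J_0\cap J_1$-equivariant. Summing the translates of $f$ over incident simplices of the tree gives $G$-maps between the coinduced modules, and also between the induced modules. For a coadmissible $D(G)_\theta$-module $N$, let
\[t^n\colon H^n(\fg,\cL(N,B_i))^{J_i}\to H^n(\fg,\cL(N,B_j))^{J_j}\]
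be $f$ followed by the sum over $J_j/(J_0\cap J_1)$. Put $d_n=\dim\ker t^n+\dim\coker t^{n-1}$.

\begin{cor}\label{twoterm}\hfill
\be
\item If $\coind_{J_i}^GB_i\to\coind_{J_j}^GB_j$ is surjective with kernel $M$, then $\dim\Ext^n_G(N,M)=d_n$.
\item If $\ind_{J_i}^G\cL(N,B_i)\to\ind_{J_j}^G\cL(N,B_j)$ is injective with cokernel $X$, then $\dim H_{4-n}(\oG,X)=d_n$.
\ee
\end{cor}
\begin{proof}
Take long exact sequences and apply Shapiro's lemma. In (a), Proposition \ref{compare} identifies every third map with $t^n$. In (b), \eqref{compact} identifies the map on $H_{3-n}$ with $[J_i:J_0\cap J_1]\,e_{J_j}f$, which is a non-zero multiple of $t^n$.
\end{proof}

\subsection{Galois deformations and the conifold algebra}
Let $\sigma_C$ be a deformation of $\sigma$ to an Artin local $K$-algebra $C$. All its Sen weights are zero, so its Sen module descends to a free $F\otimes_{\Q_p}C$-module of rank two with a nilpotent endomorphism \cite[\S2]{Fon}. This has a component $\Theta_\tau$ for each embedding $\tau\colon F\to K$. If the determinant is fixed then $\tr\Theta_\tau=0$.

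\begin{lem}\label{Sen}
Choose a basis of the Sen module over $R_\sigma$ and write $2\Theta=\left(\begin{smallmatrix}x&y\\z&-x\end{smallmatrix}\right)$. Then $R_\sigma=K[[x,y,z]]$.
\end{lem}
\begin{proof}
We have $H^0(F,\ad^0\sigma)=0$, and $H^2(F,\ad^0\sigma)=0$ by Tate duality. So the space of all deformations with fixed determinant is formally smooth of dimension $3[F:\Q_p]$. It suffices to show that the entries of the $\Theta_\tau$ are coordinates on it, that is, that a first-order deformation with zero Sen operator is trivial. By Sen's theorem \cite{Sen}, inertia acts on such a deformation through a finite quotient. Its class is then unramified, and the space of unramified classes has the same dimension as $H^0(F,\ad^0\sigma)$.
\end{proof}

Give the variables of $K[[a_1,a_2,b_1,b_2]]$ the weights $1,1,-1,-1$. Let $R_n$ be the part of weight $n$ and let $R=R_0$. It is well known that $\Hom_R(R_m,R_n)=R_{n-m}$.

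\begin{defn} The \emph{conifold algebra} is $\Lambda=\End_R(R\oplus R_{-1})=\left(\begin{smallmatrix}R&R_1\\R_{-1}&R\end{smallmatrix}\right)$. We write $k_1$ and $k_0$ for the simple modules attached to the summands $R$ and $R_{-1}$.\end{defn}

The relations in Theorem \ref{ThmB} allow one to permute the $a$'s in a path among themselves, and likewise the $b$'s. So $\Lambda$ is the completed path algebra of that quiver with relations. Put $\lambda=\frac12(a_1b_1+a_2b_2)$ and make $R$ an $R_\sigma$-algebra by sending $X=2\Theta$ to the matrix $(a_ib_j)-\lambda$.

\begin{lem}\label{conifold}\hfill
\be
\item $R=R_\sigma[\lambda]/(\lambda^2+\det X)$.
\item $R_1$ is the module of row vectors $R_\sigma^2$, with $\lambda$ acting by right multiplication by $X$. Similarly $R_{-1}$ is the module of column vectors, with $\lambda$ acting by left multiplication by $X$.
\item Multiplication maps $R_{-1}\otimes_RR_1$ bijectively onto the maximal ideal of $R$.
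\ee
\end{lem}
\begin{proof}
(a) The only relation among the $a_ib_j$ is $\det(X+\lambda)=0$.

(b) We have $\lambda a_i=\sum_jX_{ij}a_j$. So $a_1,a_2$ generate $R_1$ over $R_\sigma$, and they form a basis because $R_1$ has rank two. Likewise $\lambda b_j=\sum_ib_iX_{ij}$.

(c) The tensor product is topologically spanned by the elements $m\,b_j\otimes a_i$ with $m$ a monomial in $R$. The relations $(a_kb_l)b_j=(a_kb_j)b_l$ and $(a_kb_l)a_i=(a_ib_l)a_k$ show that such an element depends only on the monomial $mb_ja_i$.
\end{proof}

\begin{prop}\label{tilting}
There is an equivalence between $\sD^b_\bP(\fY_\sigma)$ and the bounded derived category of $\Lambda$-modules of finite length that sends $\cO_\bP$ to $k_1$ and $\cO_\bP(-1)[1]$ to $k_0$. The dimensions of $\Ext^n_\Lambda(k_i,k_j)$ for $n=0,1,2,3$ are $(1,0,0,1)$ if $i=j$ and $(0,2,2,0)$ if $i\neq j$, and the higher groups vanish.
\end{prop}
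\begin{proof}
A traceless matrix preserving the line through $a\neq0$ has the form $(a_ib_j)-\lambda$ for a unique $b$. So $\fY_\sigma$ is the base change to $R_\sigma$ of $\{(a,b):a\ne0\}/\mathbb G_m$, the total space of $\cO(-1)^2$ over $\bP$. The bundle $\cO\oplus\cO(1)$ is a tilting generator, so $\cF\mapsto R\Gamma(\cF)\oplus R\Gamma(\cF(-1))$ is the required equivalence \cite[\S3]{VdB}. The dimensions follow from
\[\Ext^n(\cO_\bP(i),\cO_\bP(j))=\bigoplus_{r+s=n}H^r\Big(\bP,\textstyle\bigwedge^s(\cO(-1)^2)(j-i)\Big).\qedhere\]
\end{proof}

\section{Topics in the geometry of the upper half plane}

\subsection{Resolutions along the tree}
For an edge $e$ of the tree, let $U_e\subset\Omega$ be the preimage of its midpoint under the reduction map. If $a$ and $\bar a$ are the orientations of $e$, then $\bP^1\setminus U_e$ consists of two open discs $O_a$ and $O_{\bar a}$, where $a$ points into $O_a$. For a vertex $v$, let $U_v$ be the complement of the discs $O_a$ with $a$ starting at $v$. We write $U_0$ and $U_1$ for the affinoids of this form that are stable under $J_0$ and $J_1$.

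The $U_v$ form an admissible cover of the Stein space $\Omega$, with pairwise intersections $U_e$ and no triple intersections. So for every vector bundle $\cF$ the sequence
\begin{equation}\label{Cech}0\to\cF(\Omega)\to\prod_v\cF(U_v)\to\prod_e\cF(U_e)\to0\end{equation}
is exact. Here and below, an element of a product over edges is a family indexed by oriented edges which changes sign under $a\mapsto\bar a$. There is a second resolution, in which vertices and edges change places. Let $\res_a$ be the residue on $U_e$, normalised to give the sum of the residues in $O_{\bar a}$ of a rational form.

\begin{prop}\label{residue}
For every vector bundle $\cF$ on $\Omega$, the sequence
\[0\to(\cF^\vee\otimes\Omega^1)(\Omega)\to\prod_e\cF(U_e)'\xrightarrow{\ \delta\ }\prod_v\cF(U_v)'\to0\]
is exact. The first map is $\eta\mapsto(f\mapsto\res_a\langle\eta,f\rangle)_a$, and $\delta(\mu)_v$ is the sum of the $\mu_a$ with $a$ starting at $v$.
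\end{prop}
\begin{proof}
The sequence is additive and functorial in $\cF$, and $\cF$ is a summand of a free bundle of finite rank \cite[Appendix A]{Koh2}. So we may take $\cF=\cO$.

Let $B_a$ be the space of bounded analytic functions on $O_a$, required to vanish at $\infty$ if $\infty\in O_a$. Let $U$ be one of the $U_e$ or $U_v$. The orthonormal basis of $\cO(U)$ in \cite[Proposition 4.1.9]{AW1} shows that the Cauchy transform $\hat\mu(w)=\mu(1/(w-z))$ identifies $\cO(U)'$ with the sum of the $B_a$ over the holes $O_a$ of $U$. On putting $f_a=\hat\mu_a|_{O_a}$, the map $\delta$ becomes
\[\prod_aB_a\to\prod_aB_a,\qquad\delta(f)_a=f_a-\sum_{c\to a}f_c|_{O_a},\]
where $c\to a$ means that $c\ne\bar a$ and $c$ ends where $a$ starts.

Suppose that $\delta(f)=0$. Applying the relation repeatedly extends each $f_a$ analytically to $O_a\cup\Omega$. The function $g=f_a+f_{\bar a}$ on $\Omega$ is the sum of the $f_c$ over all $c$ ending at the start of $a$, so it is independent of $a$. Conversely, the Mittag-Leffler decomposition writes any $g\in\cO(\Omega)$ uniquely in this form. The residue theorem gives $\res_a(g(z)\,dz/(w-z))=f_a(w)$ for $w\in O_a$. This identifies $\ker\delta$ with $\Omega^1(\Omega)$ by the stated map.

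To see that $\delta$ is surjective, let $(g_a)\in\prod B_a$ and fix a vertex $v_0$. Define $\phi^a\in\prod B_b$ by $\phi^a_b=g_a|_{O_b}$ if $O_b\subseteq O_a$, and $\phi^a_b=0$ otherwise. Then $\delta(\phi^a)$ has the entry $g_a$ at $a$ and zero elsewhere. We correct the $\phi^a$ by elements of $\ker\delta$ to make their sum converge.

If $a$ points away from $v_0$, put $\psi^a=0$; each $O_b$ lies in only finitely many such $O_a$. If $a$ points towards $v_0$ from distance $n$, choose $x\in F\cap O_{\bar a}$. Choose also a polynomial $h$ in $1/(w-x)$ without constant term such that $|g_a-h|\le p^{-n}$ on all the discs $O_b\subsetneq O_a$. This is possible because these discs lie in one closed subdisc of $O_a$. Put $\psi^a_b=h|_{O_b}$ if $x\notin O_b$, and $\psi^a_b=0$ otherwise. Then $\delta(\psi^a)=0$. If $b$ is nearer to $v_0$ than $a$ is, then $x\notin O_b$ exactly when $O_b\subsetneq O_a$, so $|\phi^a_b-\psi^a_b|\le p^{-n}$. Hence $\sum_a(\phi^a-\psi^a)$ converges in $\prod B_b$ to a preimage of $(g_a)$.
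\end{proof}

\subsection{Lie algebra cohomology of connections}
We let $\fg$ act on any vector bundle with connection on $\Omega$ through its action on $\bP^1$ by vector fields. Let $\xi_0,\xi_1,\xi_2$ be the basis of $\fg$ such that $\xi_j$ acts as $z^j\partial_z$.

\begin{lem}\label{gcoh}
Let $\cE$ be a vector bundle with connection on $\Omega$, with de Rham cohomology $H^i_\dR$. The groups $H^i(\fg,\cE(\Omega))$ for $i=0,2,3$ are $H^0_\dR$, $H^1_\dR$ and $0$, and there is an exact sequence
\[0\to H^1_\dR\to H^1(\fg,\cE(\Omega))\to H^0_\dR\to0.\]
If $\cE$ is $G$-equivariant then so are these maps.
\end{lem}
\begin{proof}
The kernel $\fb^0$ of the surjection from $\cO\otimes\fg$ to the tangent sheaf is a bundle of Borel subalgebras that acts trivially on $\cE$. Its Lie algebra cohomology sheaves are $\cO$, $\cO$ and $0$, with their usual connections and equivariant structures. The Hochschild--Serre spectral sequence
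\[H^i_\dR(\cE\otimes H^j(\fb^0))\Rightarrow H^{i+j}(\fg,\cE(\Omega))\]
has only the two columns $i=0,1$.
\end{proof}

\begin{prop}\label{Weyl}
Let $\cV$ and $\cW$ be vector bundles with connection on $\Omega$, and let $U$ be an affinoid subdomain. The natural map
\[(\cV^\vee\otimes\cW)(U)\to\cH:=\cL(\cV(\Omega),\cW(U))\]
induces an isomorphism on $H^*(\fg,-)$.
\end{prop}
\begin{proof}
For $\phi\in\cH$ put
\[y\phi=z\circ\phi,\qquad\phi u=\phi\circ z-z\circ\phi,\qquad\phi\partial=\phi\circ\xi_0.\]
Then $u$ and $\partial$ make $\cH$ a right module over the Weyl algebra, with $\partial u-u\partial=1$.

Restriction to the diagonal of $\Omega\times U$ gives an exact sequence of Fr\'echet $\cO(U)$-modules
\[0\to\cV(\Omega)\widehat\otimes\cO(U)\xrightarrow{\,z\otimes1-1\otimes z\,}\cV(\Omega)\widehat\otimes\cO(U)\to\cV(U)\to0.\]
It splits continuously, because $\cV(U)$ is finitely generated and projective. Taking continuous $\cO(U)$-linear maps into $\cW(U)$, we find that $u\colon\cH\to\cH$ is surjective with kernel $(\cV^\vee\otimes\cW)(U)$. So we must show that $\overline\cH=\cH/\ker u$ has no $\fg$-cohomology.

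We have $[\xi_j,y]=y^j$, so the Lie algebroid $K[y]\otimes\fg$ acts on $\overline\cH$. The kernel of its anchor map has the basis
\[\sh=\xi_1-y\xi_0,\qquad\se=\xi_2-2y\xi_1+y^2\xi_0,\qquad[\sh,\se]=\se.\]
By Hochschild--Serre it suffices to show that $\fb=K\sh\oplus K\se$ has no cohomology on $\overline\cH$. One computes $\sh\phi=-\phi u\partial$ and $\se\phi=-\phi u^2\partial$. Identify $\overline\cH$ with $\cH$ by $\phi\mapsto\phi u$, and put $\alpha=\partial u$. Up to sign, the Chevalley--Eilenberg complex of $\fb$ becomes
\[\cH\xrightarrow{d^0}\cH^2\xrightarrow{d^1}\cH,\qquad d^0\psi=(\psi\alpha,\psi u\alpha),\qquad d^1(f,g)=fu\alpha-g(\alpha+1).\]
Since $\alpha u-u\alpha=u$ and $\alpha-u\partial=1$, the map $r(f,g)=f-(fu-g)\partial$ satisfies $rd^0=1$. The kernel of $r$ consists of the pairs $(c\partial,c(\alpha-1))$ with $c\in\cH$, and $d^1$ sends this pair to $c\alpha^2-c(\alpha^2-1)=c$. So the complex is exact.
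\end{proof}

\subsection{The Drinfeld bundles}
Let $f\colon\Sigma_n\to\Omega$ be the $n$th Drinfeld covering modulo $\varpi^\Z$. It is a $G$-equivariant torsor under $D^\times/\varpi^\Z(1+\varpi^n\cO_D)$. We normalise the actions so that the diagonal copy of $F^\times$ in $G\times D^\times$ acts trivially. For a finite-dimensional smooth representation $\tau$ of $D^\times/\varpi^\Z$ and large $n$, put $\cV_\tau=(\tau\otimes f_*\cO)^{D^\times}$. The functor $\tau\mapsto\cV_\tau$ respects direct sums, tensor products, duals and central characters. The spaces $\cV_\tau(U_i)$ are Banach representations of $J_i$ on which $\fg$ acts through the connection \cite[\S2.2]{Su}. We need the following known results.

\begin{thm}\label{known} Let $\tau$ be absolutely irreducible and let $K$ be large enough. The de Rham differential of $\cV_\tau$ on $\Omega$ has closed image, and the following hold.
\be
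\item If $\tau=\psi\circ\Nrd$, then $\cV_\tau\cong\cO\otimes(\psi\circ\det)$.
\item $H^0_\dR(\cO)=K$. Residues identify $H^1_\dR(\cO)$ with the space of $K$-valued measures on $\bP^1(F)$ of total value zero, which is the dual $\St'$ of the Steinberg representation.
\item If $\dim\tau>1$, then $H^0_\dR(\cV_\tau)=0$ and $H^1_\dR(\cV_\tau)\cong\pi_\tau'\oplus\pi_\tau'$. Here $\pi_\tau$ is the Jacquet--Langlands transfer of $\tau^\vee$, which is supercuspidal.
\item If $\dim\tau>1$, then $(\cV_\tau\otimes\Omega^1)(\Omega)$ is coadmissible, and hence so is $\cV_\tau(\Omega)$.
\ee
\end{thm}
\begin{proof}
The image is closed because $\Sigma_n$ is Stein \cite[Corollary 3.2]{GK}. Part (a) is the description of the geometric components of the tower; see \cite{Str} and \cite{Tay}. Part (b) is in \cite{SS}. Part (c) is \cite[Th\'eor\`eme 0.4]{CDN}; see also \cite[\S1]{Su}. Part (d) is proved in \cite[\S6.2]{QS}.
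\end{proof}

\begin{prop}\label{Gcoh}
Let $\tau$ be absolutely irreducible with trivial central character. Then $H^i(\oG,\cV_\tau(\Omega))$ is one-dimensional if $\tau=1$ and $i\in\{0,3\}$, and zero otherwise.
\end{prop}
\begin{proof}
For a smooth representation $Y$ of $\oG$, the groups $H^i_\infty(Y')$ are dual to the homology of $(Y\otimes\epsilon)^{J_1}\to Y^{J_0}$. Both terms vanish if $Y$ is supercuspidal, as $Y$ has no Iwahori-fixed vectors. For a quadratic character $\psi\ne1$ the complex is exact when $Y$ is $\psi\circ\det$ or $\St\otimes(\psi\circ\det)$. Finally $H^*_\infty(K)$ is $K$ in degree $0$, and $H^*_\infty(\St')$ is $K$ in degree $1$.

By Theorem \ref{known}, Lemma \ref{gcoh} and \eqref{SEScoh}, this settles the case $\tau\neq1$. For $\tau=1$ it remains to show that $H^1(\fg,\cO(\Omega))$, an extension of $K$ by $\St'$, has $H^*_\infty=0$. Equivalently, we must show that $1\in K$ has no $G$-invariant lift.

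The divergence cocycle $c(\xi)=\partial_z(\xi z)$ is a lift. For $g\in G$, the difference $gc-c$ is the class of $d\log(g(dz)/dz)$, which is the measure $2\delta_\infty-2\delta_{g\infty}$. If $c+\mu$ were invariant for some $\mu\in\St'$, then $\mu-2\delta_\infty$ would be a non-zero invariant measure on $\bP^1(F)$. No such measure exists: $G$ permutes the balls transitively, and each ball is a disjoint union of $q$ balls.
\end{proof}

The next lemma is of the type studied by Prasad \cite{Pra}.

\begin{lem}\label{sign}
Let $\tau$ be $\rho$ or $\pi$, with central character $\theta=\chi^{\pm1}$, and write $\Nrd$ also for $\det$. Up to scalars there is a unique non-zero bilinear form $b$ on $\tau$ with $b(gv,gw)=\theta(\Nrd g)\,b(v,w)$. It satisfies $b(w,v)=\chi(-1)\,b(v,w)$.
\end{lem}
\begin{proof}
Existence and uniqueness follow from $\tau^\vee\cong\tau\otimes(\theta\circ\Nrd)^{-1}$; see \cite{BH}. To find the sign, extend scalars to $\overline K$. Choose a quadratic field $E$ in $D$ or in $M_2(F)$, and an invertible element $j$ that acts on $E$ by Galois conjugation. Then $j^2\in F^\times$ and $\Nrd j=-j^2$. The restriction of $\tau$ to $E^\times$ is a sum of characters with multiplicity one \cite{Wal}. If $v$ is an eigenvector, the only eigenline that can pair non-trivially with $v$ is spanned by $jv$. So $b(v,jv)\ne0$, and
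\[\theta(j^2)\,b(jv,v)=b(jv,j^2v)=\theta(-j^2)\,b(v,jv).\qedhere\]
\end{proof}

\section{Applications to locally analytic representations}

From now on $\cV=\cV_\rho$ and $\cF=\cV\otimes\cO(-1)$, so that $S=\cF(\Omega)$.

\subsection{Extension groups}

\begin{prop}\label{table}
The dimensions of $\Ext^n_G(M_i,M_j)$ for $n=0,1,2,3$ are $(1,0,0,1)$ if $i=j$ and $(0,2,2,0)$ if $i\ne j$. The higher groups vanish.
\end{prop}
\begin{proof}
The representation $\pi$ is compactly induced from a finite-dimensional smooth representation $\kappa$ of $J_0$ or $J_1$ \cite{BH}. So $M_0$ is coinduced from $\kappa'$, which is a module over a semisimple direct factor of $D^\infty(J_i)_\chi$. Hence $M_0$ is injective over $D^\infty(G)_\chi$.

Now $H^n(\fg,M_0)$ is $M_0$ for $n=0,3$ and zero otherwise. By Lemma \ref{gcoh} and Theorem \ref{known}(c), $H^n(\fg,M_1)$ is $M_0^2$ for $n=1,2$ and zero otherwise. The spectral sequences \eqref{HS} degenerate and give the three cases that involve $M_0$.

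For $\Ext_G^n(M_1,M_1)$, apply Corollary \ref{twoterm}(a) twice to the resolution \eqref{Cech}: first for the bundle $\cV$ with $N=M_1$, and then for $\cV^\vee\otimes\cV$ with $N=K$. By Proposition \ref{Weyl} the maps $t^n$ in the two cases are the same. Therefore
\[\dim\Ext^n_G(M_1,M_1)=\dim H^n(\oG,\cV_{\rho^\vee\otimes\rho}(\Omega)).\]
The trivial representation occurs once in $\rho^\vee\otimes\rho$, so Proposition \ref{Gcoh} completes the proof.
\end{proof}

The functors $-\otimes W$ and $-\otimes W^*$ between $D(G)_\chi$-modules and $D(G)_\zeta$-modules are exact, are adjoint to each other on both sides, and preserve coadmissibility \cite{JLS}. Let $TM$ be the generalised kernel of $\fc$ on $M\otimes W$, and let $T^*N=N\otimes W^*$.

\begin{lem}\label{transl}
We have $TM_0=0$ and $TM_1=S$, and $S$ is a direct summand of $M_1\otimes W$. There is an exact sequence
\begin{equation}\label{wall}0\to\tM\to T^*S\to M_1\to0.\end{equation}
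Moreover $\Hom_G(M_0,\tM)=0$.
\end{lem}
\begin{proof}
The element $\fc$ acts on $M_0\otimes W$ by $4$, and on $\cV\otimes\cO(k)$ by $(k+1)^2$. Tensor the sequence $0\to\cO(-1)\to W\otimes\cO\to\cO(1)\otimes\det\to0$ with $\cV$, tensor its dual with $\cF$, and take global sections. This gives all but the last claim. The stabiliser in $\fg$ of a point acts on the fibre of $\cV\otimes\Omega^1$ through a non-trivial character, so $\tM^\fg=0$.
\end{proof}

\begin{cor}\label{ExtS}
We have $\End_G(S)=K$ and $\dim\Ext^1_G(S,S)=3$. The map $\Ext^2_G(V\otimes M_0,M_1)\to\Ext^2_G(\tM,M_1)$ is an isomorphism of four-dimensional spaces, and there is an exact sequence
\begin{equation}\label{E23}0\to\Ext^2_G(S,S)\to\Ext^2_G(\tM,M_1)\to\Ext^3_G(M_1,M_1)\to\Ext^3_G(S,S)\to K\to0.\end{equation}
\end{cor}
\begin{proof}
The sequence \eqref{dRseq} does not split, by Lemma \ref{transl}. So Proposition \ref{table} shows that $\Ext^*_G(\tM,M_1)$ has dimensions $(0,3,4,1)$. Since $\fc$ is invertible on the complement of $S$ in $M_1\otimes W$, we have
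\[\Ext^n_G(S,S)=\Ext^n_G(S,M_1\otimes W)=\Ext^n_G(T^*S,M_1).\]
Now use the long exact sequence of \eqref{wall}.
\end{proof}

Thus Lemma \ref{bricks} applies to
\[\cA=\langle S\rangle\qquad\text{and}\qquad\cB=\langle M_0,M_1\rangle.\]
By Lemma \ref{transl}, the functors $T\colon\cB\to\cA$ and $T^*\colon\cA\to\cB$ are exact and adjoint on both sides. Let $\Phi$ be the functor that Lemma \ref{bricks} gives on $\cA$, and let $\Phi_0$ and $\Phi_1$ be those on $\cB$. We may take $\Phi_1=\Phi T$. The ring $A=\End(\Phi)$ is complete and local, and its maximal ideal $\fm$ satisfies $\dim\fm/\fm^2=3$. We identify $\cA$ with the category of $A$-modules of finite length. The Casimir operator defines a central element $\fc\in\fm$.

\subsection{Residue pairings}
For coadmissible modules $M$ and $N$ with the same central character $\theta$, let $\Bil(M,N)$ be the space of continuous bilinear forms on $M\times N$, twisted by $\theta\circ\det$. It is a $D(\oG)$-module. It is the union of the spaces of bilinear forms on the Banach completions $M_r\times N_r$. So it is exact in each variable, and its $\fg$-homology is smooth by Proposition \ref{compare}.

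\begin{defn} For $M,N\in\cA$ put $\cK^i(M,N)=H_{4-i}(\oG,\Bil(M,N))$.\end{defn}

This is a contravariant $\delta$-functor in each variable, zero for $i<0$. By \eqref{SEShom}, $\cK^0(M,N)$ is the space of $\fg$-invariant forms on which $J_1$ acts by $\epsilon$ and whose average over $J_0$ is zero. These are the $G$-equivariant pairings with values in harmonic cochains.

Lemma \ref{sign} and Theorem \ref{known}(a) give a perfect equivariant pairing
\[\langle\ ,\ \rangle\colon\cF\otimes\cF\to\Omega^1\otimes(\zeta\circ\det).\]
Let $a$ be an orientation of the edge fixed by $J_1$, and put $\beta(f,g)=\res_a\langle f,g\rangle$. By the residue theorem, $\beta\in\cK^0(S,S)$. It is non-degenerate, since a form on $\Omega$ whose Laurent coefficients on $U_1$ all vanish is zero.

\begin{prop}\label{duality} Let $N\in\cA$.
\be
\item $\dim\cK^i(N,S)=\dim\Ext^i_G(N,S)$ for all $i$.
\item Pulling back $\beta$ gives an isomorphism $\Hom_G(N,S)\cong\cK^0(N,S)$.
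\item Each class in $\cK^1(N,S)$ is killed by pulling back along some surjection $E\to N$ in $\cA$.
\ee
\end{prop}
\begin{proof}
(a) Put $B_0=\cF(U_0)'\otimes(\zeta\circ\det)$ and $B_1=\cF(U_1)'\otimes(\zeta\circ\det)\otimes\epsilon$. By Proposition \ref{residue}, $\coind B_1\to\coind B_0$ is surjective with kernel $S$.

On the other hand, let $U$ be the union of the $U_v$ over a finite subtree. Tate acyclicity gives an exact, hence split, sequence of Banach spaces
\[0\to\cF(U)\to\bigoplus\cF(U_v)\to\bigoplus\cF(U_e)\to0,\]
with sums over that subtree. Take continuous bilinear forms against $N$ and pass to the limit over all subtrees. We find that $\ind\cL(N,B_1)\to\ind\cL(N,B_0)$ is injective with cokernel $\Bil(N,S)$. Now compare the two parts of Corollary \ref{twoterm}.

(b) The map is injective because $\beta$ is non-degenerate, and the two spaces have the same finite dimension.

(c) Send an extension $0\to S\to E\to N\to0$ to the image of $\beta$ under the connecting map $\cK^0(S,S)\to\cK^1(N,S)$. This defines a linear map $\Ext^1_G(N,S)\to\cK^1(N,S)$. If $E$ lies in its kernel, then $\beta$ extends to $\cK^0(E,S)$, and (b) gives a retraction $E\to S$. So the map is injective, and it is bijective by (a). The class attached to $E$ dies in $\cK^1(E,S)$.
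\end{proof}

Exchanging the two arguments of a bilinear form gives an involution $s$ of $\cK^i(S,S)$.

\begin{prop}\label{signs}
The involution $s$ acts on $\cK^0(S,S)$ by $\chi(-1)$ and on $\cK^1(S,S)$ by $-\chi(-1)$. Moreover $\dim\cK^3(S,S)\le1$.
\end{prop}
\begin{proof}
The space $\cK^0(S,S)$ is spanned by $\beta$, so the first claim follows from Lemma \ref{sign}.

\emph{Step 1: four de Rham complexes.} Let $(z,w)$ be the coordinates on $\Omega\times\Omega$, let $\Delta$ be the diagonal, and put $\cE=(\cV\boxtimes\cV)\otimes(\chi\circ\det)^{-1}$. Let $\cR$, $\cR_{\log}$ and $\cR_\Delta$ be the global sections of the de Rham complex of $\cE$, of its version with logarithmic poles along $\Delta$, and of the de Rham complex of $\cE|_\Delta$. Restriction and residue give exact sequences of complexes of Fr\'echet spaces
\[0\to\cR_\rel\to\cR\to\cR_\Delta\to0,\qquad0\to\cR\to\cR_{\log}\to\cR_\Delta[-1]\to0,\]
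where $\cR_\rel$ is the logarithmic de Rham complex of $\cE(-\Delta)$. The dual sequences are exact too. The involution of $\Omega\times\Omega$ that exchanges the factors acts on everything, and we call it $s$ as well. It fixes $d\log(z-w)$, so in both sequences it acts on $\cR_\Delta$ by exchanging the factors of $\cV\otimes\cV$.

By \eqref{dRseq} and the exactness of $\Bil$, the complex $\cR'$ has homology only in degree two, namely
\[\cJ=(V^*\otimes\pi)\otimes(V^*\otimes\pi)\otimes(\chi\circ\det).\]
Since $s$ changes the sign of $dz\wedge dw$, Lemma \ref{sign} shows that $s$ acts on $\cJ_G=V^*\otimes V^*$ as $-\chi(-1)$ times the exchange of factors.

The differential of $\cR_\Delta$ has closed image, so $Y:=H_0(\cR_\Delta')$ is dual to $H^0_\dR(\cE|_\Delta)$. By Theorem \ref{known}, $Y$ is a finite sum of characters of $G$. By Lemma \ref{sign}, $Y_G$ is a line on which $s$ acts by $\chi(-1)$. The long exact sequences now give
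\begin{equation}\label{homs}H_0(\cR_\rel')=H_0(\cR_{\log}')=0,\qquad H_1(\cR_\rel')\cong Y,\end{equation}
and an exact sequence
\begin{equation}\label{IJY}H_2(\cR_{\log}')\to\cJ\to Y.\end{equation}

\emph{Step 2: the sign on $\cK^1$.} There are $G$-equivariant isomorphisms
\begin{equation}\label{twoisos}\cO(-\Delta)\cong(\cO(-1)\boxtimes\cO(-1))\otimes{\det}^{-1}\cong\Omega^2(\log\Delta).\end{equation}
They match the generators $z-w$, $(z,1)\boxtimes(w,1)$ and $dz\wedge dw/(z-w)$. The second isomorphism commutes with $s$ and identifies $\Bil(S,S)$ with $(\cR^2_{\log})'$.

The vector fields in $\fg$ generate the sheaf $\mathcal T(-\log\Delta)$ of fields tangent to $\Delta$. As $\Omega\times\Omega$ is Stein, $\cR^1_{\log}$ is therefore spanned by contractions of $\cR^2_{\log}$ with $\fg$, and Cartan's formula gives $\fg\cR^2_{\log}=d\cR^1_{\log}$. Hence $\cI:=\Bil(S,S)^\fg$ equals $H_2(\cR_{\log}')$.

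Since $Y$ is semisimple, \eqref{IJY} gives an exact sequence $\cI_G\to\cJ_G\to Y_G$. On the three-dimensional space $\Sym^2V^*\subset\cJ_G$ the involution acts by $-\chi(-1)$, so this space maps to zero in $Y_G$. Thus the $-\chi(-1)$-eigenspace of $s$ on $\cI_G$ has dimension at least three. But $\cI_G$ embeds in $\cK^1(S,S)$ by \eqref{SEShom}, and $\dim\cK^1(S,S)=3$ by Proposition \ref{duality}(a) and Corollary \ref{ExtS}. This proves the second claim.

\emph{Step 3: the bound on $\cK^3$.} Now use the first isomorphism in \eqref{twoisos}. It shows that $H_i(\fg,\Bil(S,S))=H_i(C')$, where $C$ is the Chevalley--Eilenberg complex of the global sections of $\cE(-\Delta)$.

Let $\mathfrak k$ be the kernel of $\cO\otimes\fg\to\mathcal T(-\log\Delta)$. Taking determinants gives $\mathfrak k\cong\Omega^2(\log\Delta)\cong\cO(-\Delta)$, equivariantly. The cochains that factor through $\mathcal T(-\log\Delta)$ form the subcomplex $\cR_\rel$ of $C$. The quotient is the shifted logarithmic de Rham complex of $\mathfrak k^\vee\otimes\cE(-\Delta)\cong\cE$. So there is an exact sequence
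\[0\to\cR_\rel\to C\to\cR_{\log}[-1]\to0.\]
By \eqref{homs}, $H_0(C')=0$ and $H_1(C')$ embeds in $Y$. Now \eqref{SEShom} shows that $\cK^3(S,S)=H_1(C')_G$, which has dimension at most one.
\end{proof}

\begin{cor}\label{1331}
We have $\dim\Ext^2_G(S,S)=3$, and the map $\Ext^2_G(\tM,M_1)\to\Ext^3_G(M_1,M_1)$ in \eqref{E23} is surjective.
\end{cor}
\begin{proof} By Propositions \ref{duality}(a) and \ref{signs}, $\dim\Ext^3_G(S,S)\le1$. Now use \eqref{E23}.\end{proof}

\begin{prop}\label{iota}
There is a $K$-linear anti-homomorphism $\iota\colon A\to A$ with $\iota(\fc)=\fc$ and $\iota(a)\equiv a\bmod\fm^2$ for all $a\in A$.
\end{prop}
\begin{proof}
Let $P_k\in\cA$ correspond to $A/\fm^k$, and for $M\in\cA$ put
\[\mathbb DM=\varinjlim_k\cK^0(P_k,M).\]
The right action of $A$ on $P_k$ makes this a left $A$-module. By Proposition \ref{duality}(b), $\mathbb DS$ is one-dimensional. For any surjection $E\to P_k$ in $\cA$, the map $P_l\to P_k$ factors through $E$ once $l$ is large. So $\varinjlim\cK^1(P_k,S)=0$ by Proposition \ref{duality}(c). By induction on length the same holds for every $M$ in place of $S$, and so $\mathbb D$ is exact.

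By Lemma \ref{bricks}(b), the functor $M\mapsto(\mathbb DM)^*$ is isomorphic to $\Phi$. The ring $A$ acts on this functor from the right, and $\End(\Phi)=A$. This gives an anti-homomorphism $\iota$ and natural perfect pairings $[\ ,\ ]\colon\mathbb DM\times\Phi M\to K$ such that
\[[ax,m]=[x,\iota(a)m].\]
Taking $M=S$ shows that $\iota(\fm)\subseteq\fm$. The Casimir operator is self-adjoint for $\fg$-invariant forms, so $\iota(\fc)=\fc$.

Let $\xi$ be a linear form on $\fm/\fm^2$; we must show that $\xi\circ\iota=\xi$. It corresponds to an extension $0\to S\xrightarrow{i}E\xrightarrow{j}S\to0$ on which $a\in\fm$ acts as $\xi(a)\varepsilon$, where $\varepsilon=ij$. Let $\Bil_\varepsilon\subset\Bil(E,E)$ consist of the forms $\gamma$ with $\gamma(\varepsilon m,n)=\gamma(m,\varepsilon n)$. There is an exact sequence
\[0\to\Bil(S,S)\to\Bil_\varepsilon\to\Bil(S,S)\to0.\]
The first map is pull-back by $j\times j$, and the second sends $\gamma$ to the form $\bar\gamma$ given by $\bar\gamma(jm,jn)=\gamma(\varepsilon m,n)$. The second map is onto because $\bar\gamma$ prescribes forms on $iS\times E$ and on $E\times iS$ that agree on $iS\times iS$, and $\Bil$ is exact in each variable.

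This sequence commutes with $s$. So its connecting map $\cK^0(S,S)\to\cK^1(S,S)$ is zero by Proposition \ref{signs}, and there is $\gamma\in\cK^0(E,E)\cap\Bil_\varepsilon$ with $\bar\gamma=\beta$.

An element of $\Phi E$ is a map $P_k\to E$, and pulling back $\gamma$ along it defines an $A$-linear map $\phi\colon\Phi E\to\mathbb DE$. We have $[\phi(\varepsilon m),n]=[\phi(m),\varepsilon n]$, and this expression is not identically zero because $\bar\gamma\ne0$. For $a\in\fm$,
\[\xi(a)[\phi(\varepsilon m),n]=[a\phi(m),n]=[\phi(m),\iota(a)n]=\xi(\iota a)[\phi(m),\varepsilon n].\]
Hence $\xi(\iota a)=\xi(a)$.
\end{proof}

\subsection{Proof of Theorem A}
The operator $\fc-1$ is nilpotent on each object of $\cB$. So there is a unique nilpotent natural endomorphism $\lambda$ of the identity functor of $\cB$ with $\fc=(1+\lambda)^2$. Let $u\colon N\to TT^*N$ and $\tr\colon TT^*N\to N$ be the adjunction maps, given by the identity element and the trace of $W^*\otimes W$. The following is a special case of results of Bernstein and Gelfand \cite{BG}.

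\begin{lem}\label{BG}
For $N\in\cA$ we have $\lambda^2=T^*(\fc)$ on $T^*N$. The maps $\tr\circ T(\lambda)^k\circ u$ for $k=0,1,2$ are $2$, $2$ and $2\fc$. The map $(u,T(\lambda)u)\colon N\oplus N\to TT^*N$ is an isomorphism.
\end{lem}
\begin{proof}
Let $e,f,h$ be the standard basis of $\fg$, and let $\ell=1+h\otimes h+2e\otimes f+2f\otimes e$ act on $N\otimes W^*$. A direct computation gives $\ell^2=\fc\otimes1$ and shows that the diagonal action of $\fc$ is $(1+\ell)^2$. So $\ell=\lambda$, and the three traces follow. The matrix $\left(\begin{smallmatrix}2&2\\2&2\fc\end{smallmatrix}\right)$ is invertible, so $(u,T(\lambda)u)$ is injective. Both sides have the same length in $\cA$, by \eqref{dRseq} and \eqref{wall}.
\end{proof}

The exact functor $\Phi_0T^*$ takes a two-dimensional value on $S$. Fix an isomorphism $\Phi_0T^*\cong\Phi\oplus\Phi$.

\begin{defn} Let $X=(x_{ij})\in M_2(A)$ be the matrix by which $\lambda$ acts on $\Phi_0T^*$. Put $x=\frac12(x_{11}-x_{22})$, $y=x_{12}$ and $z=x_{21}$.\end{defn}

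\begin{lem}\label{gens} The entries of $X$ lie in $\fm$, we have $X^2=\fc$, and $x,y,z$ form a basis of $\fm/\fm^2$.\end{lem}
\begin{proof}
The first claim holds because $\Phi_0T^*S=\Phi_0\tM$ and $\lambda$ kills $\tM$. The second follows from Lemma \ref{BG}.

Let $\xi$ be a linear form on $\fm/\fm^2$ that kills $x$, $y$ and $z$. Let $E$ and $\varepsilon$ be attached to $\xi$ as in the proof of Proposition \ref{iota}. Then $X$ acts on $\Phi E\oplus\Phi E$ as $c\varepsilon$, where $c=\xi(x_{11})$. So the endomorphism $\mu=\lambda-T^*(c\varepsilon)$ of $T^*E$ satisfies $\Phi_0(\mu)=0$. Its image is therefore a successive extension of copies of $M_1$, and so a direct sum of them by Proposition \ref{table}. Hence the image of $T(\mu)$ is semisimple in $\cA$.

However, $T(\mu)u=T(\lambda)u-cu\varepsilon$ is injective by Lemma \ref{BG}. So $E$ is semisimple and $\xi=0$. Thus $x,y,z$ span the three-dimensional space $\fm/\fm^2$.
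\end{proof}

\begin{thm}\label{ring} We have $A=K[[x,y,z]]$, $X=\left(\begin{smallmatrix}x&y\\z&-x\end{smallmatrix}\right)$ and $\fc=-\det X$.\end{thm}
\begin{proof}
The top left entry of $X^2=\fc$ reads $x_{11}^2+yz=\fc$. Applying $\iota$ gives $x_{11}^2+zy\equiv\fc\bmod\fm^3$, so $[y,z]\in\fm^3$. The same argument applies to every $GL_2(K)$-conjugate of $X$. Conjugating by the two elementary unipotent matrices replaces $(y,z)$ by $(y-2x-z,\,z)$ and by $(y,\,z+2x-y)$. So $[x,z]$ and $[x,y]$ also lie in $\fm^3$. Hence the graded ring $\bigoplus\fm^k/\fm^{k+1}$ is commutative, and $\iota$ acts trivially on it.

Suppose that the three commutators of $x,y,z$ lie in $\fm^k$. Then $[\fm,\fm^2]\subseteq\fm^{k+1}$. So for $g,h\in\{x,y,z\}$ we have, modulo $\fm^{k+1}$,
\[[g,h]\equiv\iota[g,h]=[\iota h,\iota g]\equiv[h,g].\]
Thus $[g,h]\in\fm^{k+1}$. By induction on $k$, the ring $A$ is commutative.

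Write $A=K[[x,y,z]]/I$, where $I$ lies in the square of the maximal ideal and is minimally generated by $n$ elements. Then $\dim\Ext^2_\cA(S,S)=\dim\Ext^2_A(K,K)=3+n$. By Lemma \ref{bricks}(d) and Corollary \ref{1331}, $n=0$. Finally, the top right entry of $X^2=\fc$ reads $y\tr X=0$, so $\tr X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
By Theorem \ref{ring} and Lemma \ref{Sen} there is an isomorphism $R_\sigma\cong A$ that takes $2\Theta$ to $X$. It takes the discriminant $-4\det\Theta$ to $\fc$. This gives the equivalence.

By adjunction, the map $\Ext^n_\cA(S,S)\to\Ext^n_G(S,S)$ is identified with $\Ext^n_\cB(T^*S,M_1)\to\Ext^n_G(T^*S,M_1)$. This is bijective by Proposition \ref{ff} below, whose proof uses only the isomorphism $R_\sigma\cong A$. So the derived functor is fully faithful, and $\Ext^*_G(S,S)=\Ext^*_A(K,K)$ is an exterior algebra on three generators.
\end{proof}

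\subsection{Proof of Theorem B}
Identify $A$ with $R_\sigma$ as above. Let $B=\End(\Phi_0\oplus\Phi_1)$, with idempotents $e_0$ and $e_1$. Then $\cB$ is the category of finite-dimensional continuous $B$-modules, and $\lambda$ is central in $B$.

\begin{thm}\label{BLambda} There is an isomorphism $B\cong\Lambda$ under which $M_i$ corresponds to $k_i$.\end{thm}
\begin{proof}
Since $\Phi_1=\Phi T$, there is a homomorphism $A\to e_1Be_1$. The two adjunctions give isomorphisms
\begin{align*}
e_iBe_1&\cong\Nat(\Phi,\Phi_iT^*),& b&\mapsto b_{T^*}\circ\Phi(u),\\
e_1Be_i&\cong\Nat(\Phi_iT^*,\Phi),& a&\mapsto\Phi(\tr)\circ a_{T^*}.
\end{align*}
They commute with $A$ and with $\lambda$.

Take $i=1$. Lemma \ref{BG} shows that $e_1Be_1$ is free over $A$ with basis $1,\lambda$, and that $\lambda^2=\fc=-\det X$ in it. So $e_1Be_1=R$ by Lemma \ref{conifold}(a).

Take $i=0$. We find that $e_0Be_1$ and $e_1Be_0$ are the modules of column and row vectors over $A$, with $\lambda$ acting by $X$. So they are isomorphic to $R_{-1}$ and $R_1$ by Lemma \ref{conifold}(b).

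Next consider the product $e_1Be_0\times e_0Be_1\to R$, which is $R$-bilinear. Define an $A$-linear map $t\colon R\to A$ by $t(r)=\Phi(\tr)\circ r_{T^*}\circ\Phi(u)$. By Lemma \ref{BG} the form $t(rr')$ on $R$ is perfect over $A$. So $t$ identifies $\Hom_R(-,R)$ with $\Hom_A(-,A)$. On the other hand, $t(ab)$ is the product of the row vector $a$ with the column vector $b$, which is a perfect pairing. Hence multiplication in $B$ identifies $e_0Be_1$ with $\Hom_R(e_1Be_0,R)$. After changing the isomorphism $e_0Be_1\cong R_{-1}$ by an automorphism, we may therefore assume that the product is the usual multiplication $R_1\times R_{-1}\to R$.

The action of $B$ on $Be_1=R\oplus R_{-1}$ now gives a homomorphism $B\to\Lambda$ that is bijective on three of the four corners. Since $\Ext^1_G(M_0,M_0)=0$, the fourth corner is $e_0Be_0=K\oplus e_0Be_1Be_0$. The composite
\[R_{-1}\otimes_RR_1\twoheadrightarrow e_0Be_1Be_0\to\End_R(R_{-1})=R\]
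is multiplication, so it is a bijection onto the maximal ideal by Lemma \ref{conifold}(c). Hence $e_0Be_0\to R$ is bijective as well.
\end{proof}

\begin{prop}\label{ff} The functor $\sD^b(\cB)\to\sD(D(G)_\chi)$ is fully faithful.\end{prop}
\begin{proof}
It suffices to show that $\Ext^n_\cB(M_i,M_j)\to\Ext^n_G(M_i,M_j)$ is always bijective. The two sides have the same dimension by Theorem \ref{BLambda} and Propositions \ref{tilting} and \ref{table}. By Lemma \ref{bricks}(d) the map is bijective for $n\le2$. It remains to show that it is surjective when $n=3$ and $i=j$. For this we express every class as a Yoneda product of classes that come from $\cB$.

For $i=1$, Corollaries \ref{ExtS} and \ref{1331} give surjections
\[\Ext^2_G(V\otimes M_0,M_1)\to\Ext^2_G(\tM,M_1)\to\Ext^3_G(M_1,M_1).\]
For $i=0$, note that $\Ext^*_G(M_0,T^*S)=\Ext_G^*(M_0\otimes W,S)=0$ and $\Ext^4_G(M_0,M_1)=0$. So \eqref{wall} and \eqref{dRseq} give surjections
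\[\Ext^2_G(M_0,M_1)\to\Ext^3_G(M_0,\tM)\to\Ext^3_G(M_0,V\otimes M_0).\]
In both cases the first group comes from $\cB$, and the maps are induced by morphisms and short exact sequences in $\cB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Combine Proposition \ref{tilting}, Theorem \ref{BLambda} and Proposition \ref{ff}. Only the skyscraper sheaves remain to be identified. They are the cones of the non-zero maps $\cO_\bP(-1)\to\cO_\bP$, so they correspond to the non-split extensions of $M_0$ by $M_1$.

The connecting map $V\to\Ext^1_G(M_0,M_1)$ of \eqref{dRseq} is injective by Lemma \ref{transl}, and so bijective. These extensions are therefore the modules $N_L$, and the resulting bijection from $\bP(K)$ to $\bP(V)(K)$ is projective linear. Changing the basis in Lemma \ref{Sen} by an element of $GL_2(K)$, we can make it equal to the chosen one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
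The scheme $\fY_\sigma$ is regular of dimension three with trivial canonical bundle, and $\bP$ is proper. So the statements follow from Theorem \ref{ThmB} and the corresponding facts about coherent sheaves: the Koszul resolution of a point, and Serre duality.
\end{proof}

\begin{rmk}\label{weights}
Let $k\ge0$. Tensoring with $\Sym^kW^*$ and taking the generalised $(k+1)^2$-eigenspace of $\fc$ is an equivalence on modules with generalised trivial infinitesimal character \cite{JLS}. By adjunction it preserves all the groups $\Ext^n_G$. It sends $M_0$ to $\pi'\otimes\Sym^kW^*$ and $M_1$ to $(\cV\otimes\cO(k))(\Omega)$. So Theorem \ref{ThmB} and Corollary \ref{CorC} hold for these modules too.
\end{rmk}

We end with the case $F=\Q_p$. If $\chi=1$, then by \cite{DLB} the dual of $N_L$ is the space $\Pi(r)^{\rm an}$ of locally analytic vectors in the unitary Banach representation attached to an irreducible de Rham representation $r$. The next result says that every locally analytic deformation of $\Pi(r)^{\rm an}$ comes from a deformation of $r$.

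\begin{cor}\label{Qp}
Suppose that $F=\Q_p$, $p\ge5$ and $\chi=1$. Passing to locally analytic vectors is an equivalence from the successive extensions of copies of $\Pi(r)$, among admissible unitary Banach representations of $\oG$, to the successive extensions of copies of $\Pi(r)^{\rm an}$, among locally analytic representations of $\oG$.
\end{cor}
\begin{proof}
By \cite{Pas}, the first category is dual to the category of modules of finite length over the deformation ring $R_r$ of $r$ with fixed determinant. This ring is formally smooth of dimension three. The functor is exact \cite[Theorem 7.1]{ST1} and fully faithful \cite{CD}. By Corollary \ref{CorC}(a) it therefore corresponds to a surjection $K[[t_1,t_2,t_3]]\to R_r$, which must be an isomorphism.
\end{proof}

\end{document}
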